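# Global regularity for the De Gregorio equation on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth solution of the De Gregorio equation on the circle exists and stays smooth for all time. No assumption is made on the size, sign, symmetry, mean or zero set of the initial vorticity. Lipschitz data already give global solutions, which is sharp in the Hölder scale. The same holds for the Okamoto–Sakajo–Wunsch equation with any transport parameter $a\ge1$, which is sharp among $a\ge 0$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $H$ be the Hilbert transform, $He^{iky}=-i\operatorname{sgn}(k)e^{iky}$. We study real solutions of

$$
\omega_t+a\,u\,\omega_y=u_y\,\omega,\qquad u_y=H\omega,\qquad \int_{\mathbb T}u=0,\qquad \omega|_{t=0}=\omega_0. \tag{1}
$$

This family [OSW] models the competition between transport and vortex stretching in the three-dimensional Euler equations. The case $a=0$ is the Constantin–Lax–Majda equation, whose smooth solutions can blow up [CLM]. The case $a=1$ is the De Gregorio equation [DG], in which the vorticity is transported as a vector field, as in the Euler equations.

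Numerical computations [OSW, JSS, LSS] led to the conjecture that for $a=1$ all smooth solutions on the circle are global. Elgindi and Jeong [EJ], working on the line, conjectured that $C^1$ is the regularity threshold. On the line, however, Chen, Hou and Huang [CHH] found blow-up from $C_c^\infty$ data.

### Previous results on the circle

- Jia, Stewart and Šverák [JSS] proved global existence and convergence to equilibrium for $a=1$ and data near $A\sin(y-y_0)$.
- Lei, Liu and Ren [LLR] proved global existence for $a=1$ when $\omega_0\ge0$ and $\sqrt{\omega_0}\in H^1$.
- Chen [C] proved global existence for $a=1$ and odd $H^1$ data of one sign on a half-period, assuming $\omega_0/y\in L^\infty$ and a weighted integral condition. For every $\alpha<1$ and $s<3/2$ he also constructed blow-up from data in $C^\alpha\cap H^s$.
- Hou, Qin and Song [HQS1] proved global existence for $a\ge1/2$ and odd $H^1$ data that are nonpositive on $(0,\pi)$. They assume a bound such as $\omega_0=O(|y|^{1/a})$, and $H\omega_0\le0$ at every zero in $(0,\pi)$. They also proved that $\omega_0=-\sin y$ blows up for every $0<a<1$.

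All of these global results require closeness to an equilibrium or a sign condition.

### New results

**Theorem A.** *Let $a\ge1$. For every Lipschitz function $\omega_0$ on $\mathbb T$, equation (1) has a unique global solution $\omega\in C(\mathbb R;H^1)\cap C^1(\mathbb R;L^2)$. If $\omega_0\in H^s$ with $s>3/2$, or $\omega_0\in C^\infty$, the solution keeps this regularity for all time.*

The case $a=1$ proves the conjecture. Combining Theorem A with the blow-up results above determines two thresholds.

- For $a\ge0$, all smooth solutions of (1) are global if and only if $a\ge1$.
- For $a=1$, "Lipschitz" cannot be replaced by $C^\alpha\cap H^s$ for any $\alpha<1$ and $s<3/2$. In particular, the periodic form of the Elgindi–Jeong conjecture is true.

Theorem A follows from a more general result, in which regularity beyond $H^1$ is needed only at the zeros of $\omega_0$.

**Theorem B.** *Let $a>1/2$ and $\omega_0\in H^1(\mathbb T)$. Suppose that at every zero $x_0$ of $\omega_0$,*

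$$
\int_{x_0-r}^{x_0+r}|\omega_0'|^2\,dx=O\big(r^{2/a-1}\big)\qquad\text{as } r\to0, \tag{Z}
$$

*where the constant may depend on $x_0$. Then the $H^1$ solution of (1) is global.*

Condition (Z) holds for all Lipschitz data if $a\ge1$, and for all $H^1$ data if $a\ge2$. If $1/2<a<1$, it holds for smooth data without simple zeros.

The proof ends with a compactness argument and gives no growth rate as $t\to\infty$. We do not address the generic convergence to equilibria suggested in [JSS].

### The method

Along trajectories, the stretching rate $v=H\omega$ obeys a Riccati equation containing a nonnegative commutator $F$. The positivity of $F$ is known from Bauer, Kolev and Preston [BKP]; see also Silvestre and Vicol [SV]. A nonnegative Lagrangian force is also used for odd solutions in [HQS1, HQS2]. This positivity shows that a singularity can only originate near a zero of $\omega_0$ whose trajectory is stretched at an unbounded rate.

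We exclude this possibility using two further identities for $F$.

1. A formula for $F''$ shows that, where $|\omega|\ll v$, a negative power of $v$ is essentially convex. Its second derivative controls the distortion of the flow map, in the spirit of the Koebe principle of one-dimensional dynamics [MS]. Large distortion on an interval therefore forces $\max v/\min v$ to be large there (Sections 3 and 4).
2. A two-point formula for $F$ shows that such a state can last only for a bounded amount of stretching (Section 5).

Since the circle has finite length, the flow can then stretch by at most $O(1/r)$ at distance $r$ from the zero. For $a=1$ the initial vorticity there is $O(r)$, so the vorticity stays bounded.

### Local theory

We use the following known facts ([OSW, BKP]; in this generality, [HQS1, Section 3]). The different normalization of $u$ in [HQS1] amounts to a time-dependent rotation.

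*For $a\in\mathbb R$ and $\omega_0\in H^1$, there is a unique maximal solution $\omega\in C([0,T);H^1)\cap C^1([0,T);L^2)$. Its mean $m$ is constant. Any additional $H^s$ regularity persists on $[0,T)$. If $T<\infty$, then $\omega$ is unbounded on $\mathbb T\times[0,T)$.*

The last assertion follows from the estimates
$$
\tfrac{d}{dt}\|\omega\|_{H^1}\le C(\|\omega\|_\infty+\|H\omega\|_\infty)\|\omega\|_{H^1},\qquad
\|H\omega\|_\infty\le C(1+\|\omega\|_\infty)\log(e+\|\omega\|_{H^1}).
$$
By the symmetry $\omega(y,t)\mapsto-\omega(y,-t)$, it suffices to consider $t\ge0$.

## 2. The commutator

In this section time is fixed and a prime denotes $\partial_y$. For real $\omega\in H^1(\mathbb T)$ with mean $m$, put
$$
v=H\omega=u',\qquad F=H(u\omega')-uv'.
$$
Write $u=\sum_{k\ne0}u_ke^{iky}$, so that $\omega=m-\sum|k|u_ke^{iky}$. Define a curve $f$ in the complex Hilbert space $\mathcal H=L^2((0,\infty),4\tau\,d\tau)$, and a function $Q\geq 0$, by
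$$
f(y)(\tau)=\sum_{k>\tau}u_ke^{i(k-\tau)y},\qquad Q(y)=6\|f'(y)\|_{\mathcal H}^2 .
$$
For an interval $J=[y_-,y_+]$, let $\langle g\rangle$ be the average of $g$ over $J$, and let $\operatorname{Var}g=\langle g^2\rangle-\langle g\rangle^2$.

**Lemma 1.** *The map $\omega\mapsto F$ is continuous from $H^1$ to $W^{2,1}$, and the following hold.*

(a) $F=\|f\|_{\mathcal H}^2\ge0$.

(b) *Almost everywhere,* $F''=Q-\frac12(v'^2+\omega'^2)$ *and* $F'^2\le\frac23FQ$.

(c) $\langle F\rangle\le\sqrt{F(y_-)F(y_+)}+\frac12(\operatorname{Var}v+\operatorname{Var}\omega)$.

(d) *For $1\le q<\infty$ and every $y_0$,*
$$
\Big\|\frac{u(y)-u(y_0)}{y-y_0}\Big\|_{L^q(|y-y_0|\le2\pi)}\le C_q\sqrt{F(y_0)}.
$$

*Proof.* First let $\omega$ be a trigonometric polynomial, and put
$$
Z=v-i(\omega-m)=2i\sum_{k\ge1}ku_ke^{iky}.
$$
We compare expressions of the form $\sum_{k,l\ge1}c_{kl}u_k\bar u_le^{i(k-l)y}$ with $c_{kl}$ real and symmetric. We call $c_{kl}$ the kernel and record it for $k\ge l$.

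(a) By definition,
$$
F=\sum_{j,n}\big(\operatorname{sgn}n-\operatorname{sgn}(j+n)\big)\,n|n|\,u_ju_n\,e^{i(j+n)y}.
$$
Only pairs of opposite signs with $|j|\ge|n|$ contribute, and $F$ has kernel $2l^2$. The kernel of $\|f\|^2$ is $\int_0^l4\tau\,d\tau=2l^2$ as well.

(b) The kernels of $F''$, $\frac12|Z'|^2$ and $Q$ are, respectively,
$$
-2l^2(k-l)^2,\qquad 2k^2l^2,\qquad 24\int_0^l\tau(k-\tau)(l-\tau)\,d\tau=4kl^3-2l^4 .
$$
The first two add up to the third, which proves the identity. By (a), $F'^2\le4\|f\|^2\|f'\|^2=\frac23FQ$.

(c) Translate so that $J=[-h,h]$. The coefficient of $u_k\bar u_l$ in $\operatorname{Re}\,(f(h),f(-h))_{\mathcal H}$ is
$$
\int_0^l4\tau\cos\big((k+l-2\tau)h\big)\,d\tau=-\frac{2l\sin((k-l)h)}{h}+\frac{2\sin (kh)\sin (lh)}{h^2}.
$$
The function $F-\frac12|Z|^2$ has kernel $-2l(k-l)$, so the first term on the right is the coefficient in its average. The second term is the coefficient in $\frac12|\langle Z\rangle|^2$. Hence
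$$
\langle F\rangle=\operatorname{Re}\,(f(y_+),f(y_-))_{\mathcal H}+\tfrac12\big(\langle|Z|^2\rangle-|\langle Z\rangle|^2\big).
$$
Now use (a) and Cauchy–Schwarz.

(d) Translate so that $y_0=0$. Let $U_j=\sum_{k\ge j}u_k$ and $g(y)=\sum_{j\ge1}U_je^{i(j-1)y}$. Then
$$
u(y)-u(0)=2\operatorname{Re}\big[(e^{iy}-1)g(y)\big],\qquad F(0)=2\sum_{j\ge1}(2j-1)|U_j|^2 .
$$
Thus the difference quotient is bounded by $2|g|$, and $\|g\|_{H^{1/2}}^2\le CF(0)$. The embedding $H^{1/2}(\mathbb T)\subset L^q$ gives (d).

Finally, $\sup_y\|f(y)\|\le\sqrt2\sum_{k\ge1} k|u_k|\le C\|\omega\|_{H^1}$, and (b) gives $\int_{\mathbb T}Q=\|\omega'\|_{L^2}^2$. So the linear map $\omega\mapsto f$ is continuous from $H^1$ to $H^1_{\rm loc}(\mathbb R;\mathcal H)$. All the assertions extend to $H^1$ by density. ∎

## 3. A differential inequality along trajectories

Fix $a>1/2$ and a maximal $H^1$ solution on $[0,T)$. Choose numbers
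$$
\max\{0,1-a\}<\alpha_0<\alpha_1<\alpha<\tfrac12,
$$
and set $\kappa=1+\alpha_0<\frac32$ and $\gamma=(\kappa+a-2)/4>0$. In Sections 3–5, all constants depend only on $a$ and these choices.

### Lagrangian notation

Let $\phi$ be the flow, $\phi_t=au(\phi,t)$ with $\phi(x,0)=x$. Since $u\in C([0,T);H^2)$, each $\phi(\cdot,t)$ is a $C^1$ diffeomorphism of the circle. From now on we regard $\omega,v,F,Q$ as functions of the label $x$ and of $t$, through $y=\phi(x,t)$. A dot denotes $\partial_t$ at fixed $x$. A prime still denotes $\partial_y=\phi_x^{-1}\partial_x$, so that

$$
(g')^{\displaystyle\cdot}=(\dot g)'-avg'. \tag{2}
$$

Apply $H$ to (1) and use the classical identity $2H(\omega H\omega)=(H\omega)^2-\omega^2+m^2$. This gives

$$
\dot\omega=v\omega,\qquad \dot v=\tfrac12(v^2-\omega^2+m^2)-aF. \tag{3}
$$

The right sides are continuous, so (3) holds for every label. With $E(x,t)=\exp\int_0^tv(x,s)\,ds$, we have

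$$
\omega=\omega_0E,\qquad \phi_x=E^a. \tag{4}
$$

### Separating off the initial data

Fix a parameter $\xi_0\in\mathbb R$. Define $\xi$ and $p$ by the linear system

$$
\dot\xi=(1-a)v\xi-\omega^2p-aF',\qquad \dot p=\xi-avp,\qquad \xi|_{t=0}=\xi_0,\quad p|_{t=0}=0. \tag{5}
$$

They approximate $v'$ and $(\log E)'$. Indeed, put $e_1=v'-\xi$ and $e_2=\omega'-\omega p$. By (2), (3) and (5),
$$
\dot e_1=(1-a)ve_1-\omega e_2,\qquad \dot e_2=(1-a)ve_2+\omega e_1 .
$$
Therefore

$$
\sqrt{e_1^2+e_2^2}=\beta E^{1-a},\qquad\text{where}\quad \beta(x)=\sqrt{(H\omega_0'(x)-\xi_0)^2+\omega_0'(x)^2}. \tag{6}
$$

These differentiations, and those below, are valid for $H^1$ solutions. By Lemma 1, the functions $\omega,v,F,F'$ are continuous in time with values in the Banach algebra $W^{1,1}(\mathbb T)$. Hence $\omega,v,E,\xi,p\in C^1([0,T);W^{1,1})$. By Fubini's theorem, their first spatial derivatives have representatives that, for almost every $x$, are absolutely continuous in $t$ and satisfy (2). We differentiate each of these five functions only once in space.

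We consider trajectories that stay in the region

$$
v>0,\qquad |\omega|+|m|\le\varepsilon v. \tag{S}
$$

There we put
$$
\mu=\xi/v,\qquad \sigma=\beta E^{1-a}/v .
$$

**Lemma 2.** *There are constants $C_1,C_2>0$ and $\varepsilon\in(0,\frac12]$, with $(1+a)\varepsilon^2\le1$, such that the following holds for each $t<T$. For almost every label satisfying* (S) *throughout $[0,t]$, we have at time $t$*

$$
|(\log v)'-\mu|\le\sigma,\qquad |(\log E)'-p|\le3\sigma, \tag{7}
$$

$$
p^2+|p'|\le C_1\big(\alpha_1\mu^2-\mu'+C_2\sigma^2\big). \tag{8}
$$

*Proof.* The constants $C$ in this proof do not depend on $\varepsilon$.

**Step 1: first-order bounds.** By (3), (S) and $F\ge0$, we have $\dot v\le\frac23v^2$. Hence $(E/v)^{\displaystyle\cdot}\ge E/3$. Let $L$ be the value of $E/v$ at the final time $t$. Then

$$
E/v\le L\ \text{ on }[0,t],\qquad \int_0^tE\,ds\le3L,\qquad |\omega_0|L\le\varepsilon, \tag{9}
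$$

where the last bound follows from (4) and (S).

The first inequality in (7) follows from (6). For the second, (2) and (5) give
$$
\big(E^a((\log E)'-p)\big)^{\displaystyle\cdot}=E^ae_1 .
$$
The right side is at most $\beta E$ in absolute value. Integrating gives $|(\log E)'-p|\le3\beta LE^{-a}=3\sigma$.

**Step 2: the main identity.** Differentiating (5) and using Lemma 1(b), we find

$$
\begin{aligned}
(\xi')^{\displaystyle\cdot}&=(1-2a)v\xi'+(1-a)v'\xi-(\omega^2p)'+\tfrac a2(v'^2+\omega'^2)-aQ,\\
(p')^{\displaystyle\cdot}&=\xi'-2avp'-av'p .
\end{aligned} \tag{10}
$$

Let $P=\kappa\xi^2/v-\xi'$, so that $\dot P=2\kappa\mu\dot\xi-\kappa\mu^2\dot v-(\xi')^{\displaystyle\cdot}$. Using $v'=\xi+e_1$ and $v\xi'=\kappa\xi^2-vP$, these three terms are
$$
\begin{aligned}
2\kappa\mu\dot\xi&=2\kappa(1-a)\xi^2-2\kappa\mu\omega^2p-2a\kappa\mu F',\\
-\kappa\mu^2\dot v&=-\tfrac\kappa2\xi^2+\tfrac\kappa2\mu^2(\omega^2-m^2)+a\kappa\mu^2F,\\
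-(\xi')^{\displaystyle\cdot}&=(2a-1)(\kappa\xi^2-vP)-(1-\tfrac a2)\xi^2-\xi e_1-\tfrac a2(e_1^2+\omega'^2)+(\omega^2p)'+aQ .
\end{aligned}
$$
Adding them gives

$$
\dot P+(2a-1)vP=2\gamma\xi^2+a\big(Q-2\kappa\mu F'+\kappa\mu^2F\big)+\mathcal E, \tag{11}
$$

where
$$
\mathcal E=-\xi e_1-\tfrac a2(e_1^2+\omega'^2)+\tfrac\kappa2\mu^2(\omega^2-m^2)-2\kappa\mu\omega^2p+(\omega^2p)'.
$$

The nonlocal terms in (11) have a good sign. Indeed, Lemma 1(b) and $\kappa<\frac32$ give $\kappa F'^2\le FQ$, so
$$
Q-2\kappa\mu F'+\kappa\mu^2F\ge0 .
$$
To estimate $\mathcal E$, use (6), $\omega'=\omega p+e_2$, and $\mu^2(\omega^2+m^2)\le\varepsilon^2\xi^2$. Young's inequality gives
$$
|\mathcal E|\le\big(\tfrac\gamma2+C\varepsilon^2\big)\xi^2+C\beta^2E^{2-2a}+C\omega^2(p^2+|p'|).
$$
Define
$$
X=E^{2a-1}P,\qquad M=E^{2a}(p^2+|p'|),\qquad D(s)=\int_0^sE^{2a-1}\xi^2 .
$$
For small $\varepsilon$, we obtain from (11)

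$$
\dot X\ge\gamma\dot D-C\beta^2E-C\omega_0^2EM,\qquad X(0)=\kappa\xi_0^2/v(x,0)\ge0. \tag{12}
$$

**Step 3: absorbing the error.** Let $Y=D(t)+\max_{[0,t]}|X|$, which is finite. We claim that

$$
M\le CL(Y+\beta^2L)\qquad\text{on }[0,t]. \tag{13}
$$

By (5), $(E^ap)^{\displaystyle\cdot}=E^a\xi$. Cauchy–Schwarz and (9) give, throughout $[0,t]$,
$$
|E^ap|\le\int_0^tE^a|\xi|\,ds\le\sqrt{3LY}.
$$
By (10),
$$
(E^{2a}p')^{\displaystyle\cdot}=\kappa\frac Ev\dot D-EX-a\,(E^a\xi+E^ae_1)\,E^ap .
$$
Since $p'=0$ initially, it follows that
$$
|E^{2a}p'|\le\kappa LY+3LY+a\big(\sqrt{3LY}+3\beta L\big)\sqrt{3LY}.
$$
This proves (13).

Now integrate (12), using (9) and (13). For $0\le s_1\le s_2\le t$,
$$
X(s_2)-X(s_1)\ge\gamma\big(D(s_2)-D(s_1)\big)-\eta,\qquad \eta=C(\varepsilon^2Y+\beta^2L).
$$
Since $X(0)\ge0$, this implies
$$
\gamma D(t)\le X(t)+\eta,\qquad -\eta\le X(s)\le X(t)+\eta\quad(0\le s\le t).
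$$
Hence $Y\le(1+\gamma^{-1})(X(t)+2\eta)$. Fix $\varepsilon$ small enough to absorb the term $\varepsilon^2Y$. Then
$$
Y\le2(1+\gamma^{-1})\big(X(t)+C\beta^2L\big).
$$
Insert this in (13) at time $t$ and divide by $E^{2a}$. The result is
$$
p^2+|p'|\le C_1\big(P/v+C\sigma^2\big).
$$
Finally,
$$
P/v=\alpha_0\mu^2-\mu'-\mu e_1/v\le\alpha_1\mu^2-\mu'+C\sigma^2,
$$
which gives (8). ∎

## 4. Convexity and distortion

The next lemma concerns functions of $y$ at a fixed time.

**Lemma 3.** *There are constants $\delta,c,C>0$ and $N\ge1$ with the following property. Let $J=[y_-,y_+]$ have length $0<d\le2\pi$. Let $v>0$, $E>0$, $\mu$ and $p$ be absolutely continuous on $J$ and satisfy* (7) *and* (8) *almost everywhere, with $\int_J\sigma^2\,dy\le\delta$. Put*
$$
v^*=\max_Jv,\qquad R=v^*/\min_Jv .
$$
*Then:*

(a) $v\le4\min_Jv$ *at one of the endpoints of $J$;*

(b) $v\ge cv^*$ *on a subinterval of length $R^{-\alpha}d$;*

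(c) $\max_JE^a\le CR^N\min_JE^a$.

*Proof.* Define
$$
\nu(y)=\mu(y)-\int_{y_-}^y(C_2\sigma^2+\delta),\qquad w(y)=v(y_-)\exp\int_{y_-}^y\nu,\qquad g=w^{-\alpha}.
$$
Then $|\nu-\mu|\le C\delta$. Since $\alpha_1<\alpha$, for small $\delta$ we have
$$
\alpha_1\mu^2\le\alpha\nu^2+C\delta^2\le\alpha\nu^2+\delta .
$$
Thus (8) implies

$$
p^2+|p'|\le C_1(\alpha\nu^2-\nu')=\frac{C_1}{\alpha}\,\frac{g''}{g}. \tag{14}
$$

In particular, $g\in W^{2,1}(J)$ is convex. By (7), $|\log(w/v)|\le\sqrt{2\pi\delta}+C\delta$. Decreasing $\delta$ if necessary, we have $v/2\le w\le2v$.

(a) The convex function $g$ attains its maximum at an endpoint. At that point, $v\le2w=2\min w\le4\min v$.

(b) Let $v(y^*)=v^*$, and put $g_*=(v^*/2)^{-\alpha}$. Then $g(y^*)\le g_*$ and $\max g\le R^\alpha g_*$. On the interval $y^*+R^{-\alpha}(J-y^*)$, convexity gives
$$
g\le g(y^*)+R^{-\alpha}\max g\le2g_* .
$$
Hence $v\ge2^{-2-1/\alpha}v^*$ there.

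(c) Divide $J$ into at most $C(1+\log R)$ intervals, on each of which $g$ is monotone and varies by a factor of at most $2$. We claim that $\int|p|\le C$ on each of them.

Both this integral and the inequality $p^2+|p'|\le Cg''/g$ are unchanged by an affine change of variable, provided $p$ is multiplied by the scale factor. They are also unchanged when $g$ is multiplied by a positive constant. We may therefore assume that the interval is $[0,1]$, that $g$ is nondecreasing, and that $1\le g\le2$.

By convexity, $0\le g'\le2$ on $[0,\frac12]$. So (14) gives $\int_0^{1/2}p^2\le C$, and $|p(z)|\le C$ at some $z\in[0,\frac12]$. Using (14) again,
$$
|p(y)|\le|p(z)|+C|g'(y)-g'(z)|\le C(1+g'(y))\qquad(0\le y\le1).
$$
Integrating proves the claim. By (7),
$$
\int_J|(\log E)'|\le\int_J(|p|+3\sigma)\le C(1+\log R),
$$
which gives (c). ∎

## 5. A bound for the stretching

**Proposition 4.** *There is a constant $K\ge1$ with the following property. Let $I$ be a compact interval of labels with $0<|I|\le1$, and put*
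$$
W(t)=|I|\max_{x\in I}\phi_x(x,t).
$$
*Let $0\le t_1\le t_2<T$. Suppose that* (S) *holds on $I\times[0,t_2]$, that $W(t_1)\le1$, and that for some choice of $\xi_0$,*

$$
\int_I\beta^2E^{2-a}v^{-2}\,dx\le\delta\qquad(t_1\le t\le t_2). \tag{15}
$$

*Then $W\le K$ on $[t_1,t_2]$.*

*Proof.* Let $J=\phi(I,t)=[y_-,y_+]$. Its length $d$ is at most $2\pi$. The integral in (15) equals $\int_J\sigma^2\,dy$, so Lemmas 2 and 3 apply at each $t\in[t_1,t_2]$. Since $d\ge|I|\min_I\phi_x$, Lemma 3(c) gives
$$
W\le C_3\,d\,R^N .
$$
Let $K_0>\max\{1,C_3\}$ be a large constant. At any time when $W\ge K_0$,

$$
d\ge R^{-N},\qquad R^N\ge K_0/(2\pi C_3). \tag{16}
$$

We work at such a time. Write $v_\pm$ and $F_\pm$ for the values at $y_\pm$, and set
$$
B=\langle v\rangle,\qquad G=\frac{B}{\sqrt{v_-v_+}},\qquad\theta=\tfrac12-\alpha>0 .
$$
By Lemma 3(a) and (b), $v_-v_+\le4(v^*)^2/R$ and $B\ge cv^*R^{-\alpha}$. Therefore

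$$
cR^\theta\le G\le R. \tag{17}
$$

**The commutator is large at an endpoint.** Let $y_e$ be an endpoint at which $v\le4v^*/R$. Take the interval in Lemma 3(b), and let $y$ lie in the half of it farther from $y_e$. Since $u'=v>0$ on $J$,
$$
\frac{u(y)-u(y_e)}{y-y_e}\ge cv^*R^{-\alpha}.
$$
By (16), this half has length at least $\frac12R^{-\alpha-N}$. Lemma 1(d) with $q=2(\alpha+N)/\theta$ shows that $F\ge c(v^*)^2R^{-2\alpha-\theta}$ at $y_e$. Since $1-2\alpha-\theta=\theta$, we obtain

$$
\frac{F_-}{v_-}+\frac{F_+}{v_+}\ge cv^*R^\theta. \tag{18}
$$

**The evolution of $G$.** Differentiating $B=\int_Iv\phi_x\,dx\big/\int_I\phi_x\,dx$ gives $\dot B=\langle\dot v\rangle+a\operatorname{Var}v$. By (3) and Lemma 1(c),
$$
\begin{aligned}
\dot B&\ge\tfrac12\langle v^2-\omega^2\rangle+\tfrac a2(\operatorname{Var}v-\operatorname{Var}\omega)-a\sqrt{F_-F_+}\\
&\ge\tfrac12\big\langle v^2-(1+a)\omega^2\big\rangle-a\sqrt{F_-F_+}\\
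&\ge-a\sqrt{F_-F_+}.
\end{aligned}
$$
The last step uses (S) and $(1+a)\varepsilon^2\le1$. We also have
$$
\dot v_\pm\le v_\pm^2-aF_\pm,\qquad 
\frac{\sqrt{F_-F_+}}{B}\le\frac1{2G}\Big(\frac{F_-}{v_-}+\frac{F_+}{v_+}\Big).
$$
Combining these inequalities,

$$
\frac{\dot G}{G}\ge-v^*+\frac a2\Big(1-\frac1G\Big)\Big(\frac{F_-}{v_-}+\frac{F_+}{v_+}\Big). \tag{19}
$$

By (16)–(19), we can fix $K_0$ so large that $W\ge K_0$ implies $G\ge2$ and
$$
\dot G/G\ge cv^*R^\theta\ge cv^*G^\theta .
$$
Thus, for some constant $c_0>0$,
$$
0<G^{-\theta}\le1\quad\text{and}\quad\frac{d}{dt}G^{-\theta}\le-c_0v^*\qquad\text{whenever }W\ge K_0 .
$$

**Conclusion.** Suppose that $W(t)>K_0$ for some $t\in[t_1,t_2]$. Let $s\in(t_1,t)$ be the last time before $t$ at which $W=K_0$. Integrating the last inequality gives $\int_s^tv^*\le1/c_0$. By (4),
$$
W(t)\le W(s)\exp\Big(a\int_s^tv^*\Big)\le K_0e^{a/c_0}.
$$
Take $K=K_0e^{a/c_0}$. ∎

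## 6. Proof of the theorems

Assume the hypotheses of Theorem B, and suppose that $T<\infty$. We will show that every label $x_0$ has a neighborhood $U$ such that $\omega$ is bounded on $U\times[0,T)$. By compactness of $\mathbb T$, this contradicts the continuation criterion. In this section, constants may depend on the solution and on $x_0$.

Put $b=\min\{a,2\}$. Since $\omega_0\in H^1$, condition (Z) at a zero $x_0$ is equivalent to

$$
\int_{x_0-r}^{x_0+r}|\omega_0'|^2\le Cr^{2/b-1}\qquad(0<r\le2\pi). \tag{20}
$$

By Cauchy–Schwarz, this implies

$$
\sup_{|x-x_0|\le r}|\omega_0(x)|\le\int_{x_0-r}^{x_0+r}|\omega_0'|\le Cr^{1/b}. \tag{21}
$$

### Step 1. Restarting near $T$

Condition (Z) holds at every time $t_0<T$. Indeed, by (4) the zeros at time $t_0$ are the images of the zeros of $\omega_0$, and
$$
\partial_x\omega=\omega_0'E+\omega_0\,\partial_xE,\qquad E(\cdot,t_0)\in H^1 .
$$
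By (20) and (21), the integral of $|\partial_x\omega|^2$ over $|x-x_0|\le r$ is $O(r^{2/b-1})+O(r^{2/b})$. The map $\phi(\cdot,t_0)$ is bi-Lipschitz, so the same bound holds in the variable $y$.

We may therefore take a time close to $T$ as the initial time, and assume that

$$
|m|\,T\le\varepsilon/4. \tag{22}
$$

### Step 2. Trajectories that are not stretched fast enough

For every label $x$ and every $s<T$, we claim that

$$
v(x,s)\le\frac1{2(T-s)}\quad\Longrightarrow\quad|\omega(x,t)|\le2|\omega(x,s)|\ \text{ for }s\le t<T. \tag{23}
$$

Let $\bar v(t)=(2T-s-t)^{-1}$. By (22), $\bar v\ge|m|$, so $\dot{\bar v}=\bar v^2\ge\frac12(\bar v^2+m^2)$. On the other hand, (3) gives $\dot v\le\frac12(v^2+m^2)$. By comparison, $v\le\bar v$ on $[s,T)$. Since $\int_s^T\bar v=\log2$, (23) follows.

If $v(x_0,s)<\frac1{2(T-s)}$ for some $s$, the same holds for nearby labels, and (23) gives the required neighborhood. So we may assume that

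$$
v(x_0,t)\ge\frac1{2(T-t)}\qquad\text{for all }t\in[0,T). \tag{24}
$$

Then $E(x_0,t)\to\infty$ as $t\to T$. Along this trajectory, (3) gives
$$
\frac{d}{dt}\,\frac{v^2+\omega^2+m^2}{E}=-\frac{2avF}{E}\le0 .
$$
Hence $\omega_0(x_0)^2E=\omega^2/E$ is bounded, which forces $\omega_0(x_0)=0$. In particular, (20) and (21) hold at $x_0$.

### Step 3. The choice of $\xi_0$

We claim that there is a constant $A$ such that, for every $0<r\le1$ and a suitable $\xi_0=\xi_0(r)$,

$$
\sup_{|x-x_0|\le r}|\omega_0|\le Ar^{1/b},\qquad\int_{x_0-r}^{x_0+r}\beta^2\,dx\le A^2r^{2/b-1}. \tag{25}
$$

In view of (20) and (21), only $H\omega_0'-\xi_0$ needs to be estimated. On the period centered at $x_0$, write $\omega_0'=h_1+h_2$, where $h_1$ is the restriction to $|x-x_0|\le2r$. Set $\xi_0=Hh_2(x_0)$.

By (20), $\|Hh_1\|_{L^2}^2\le Cr^{2/b-1}$. The kernel of $H$ is $\frac1{2\pi}\cot\frac{x-z}2$. So for $|x-x_0|\le r$, (21) gives
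$$
|Hh_2(x)-\xi_0|\le Cr\int_{2r<|z-x_0|\le\pi}\frac{|\omega_0'(z)|}{|z-x_0|^2}\,dz\le Cr\sum_{j\ge1}(2^jr)^{1/b-2}\le Cr^{1/b-1}.
$$
The series converges because $b>1/2$. This proves (25).

### Step 4. Boundedness near $x_0$

Put $\Omega=A(2K)^{1/b}$. Choose $\lambda>0$, and then $t_1\in(0,T)$, so that

$$
\Omega+|m|\le\varepsilon\lambda,\qquad A^2(2K)^{2/b-1}\le\delta\lambda^2,\qquad 4\lambda<\frac1{2(T-t_1)}. \tag{26}
$$

Along the trajectory of $x_0$ we have $\omega=0$, and $|m|\le\varepsilon v/2$ by (22) and (24). By continuity, there is $r_0\in(0,1]$ such that every label with $|x-x_0|\le r_0$ satisfies (S) on $[0,t_1]$, and also
$$
v(x,t_1)>\lambda,\qquad r_0\,\phi_x(x,t_1)\le1 .
$$

Fix a label $x_1$ with $0<r=|x_1-x_0|\le r_0$. Let $I$ be the interval with endpoints $x_0$ and $x_1$, and take $\xi_0=\xi_0(r)$. Then $W(t_1)\le1$. Let $t_2$ be the supremum of the times $t\in[t_1,T)$ such that

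$$
\min_Iv\ge\lambda\quad\text{and}\quad W\le2K\qquad\text{throughout }[t_1,t]. \tag{27}
$$

Consider any $t\in[t_1,t_2]$ with $t<T$. On $I$ the rate $v$ has been positive since time $0$, so $E\ge1$. Hence $rE^b\le rE^a\le2K$. By (25) and (26),

$$
|\omega|\le Ar^{1/b}E\le\Omega\qquad\text{on }I, \tag{28}
$$

and
$$
\int_I\beta^2E^{2-a}v^{-2}\,dx\le\lambda^{-2}A^2r^{2/b-1}\max_IE^{2-b}\le\lambda^{-2}A^2(2K)^{2/b-1}\le\delta .
$$
Thus (15) holds, and (S) continues to hold on $I$ by (26)–(28). Proposition 4 now improves the bound $W\le2K$ to $W\le K$.

If $t_2=T$, then (28) gives $|\omega(x_1,t)|\le\Omega$ on $[t_1,T)$.

If $t_2<T$, the second inequality in (27) is strict at $t_2$. So $\min_Iv(\cdot,t_2)=\lambda$. By Lemma 3(a), at one endpoint of $I$ we have
$$
v(\cdot,t_2)\le4\lambda<\frac1{2(T-t_2)} .
$$
By (24), that endpoint is not $x_0$, so it is $x_1$. Then (23) and (28) give $|\omega(x_1,t)|\le2\Omega$ on $[t_1,T)$.

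The numbers $\Omega$ and $t_1$ do not depend on $x_1$, and $\omega$ is bounded up to time $t_1$. Therefore $\omega$ is bounded on $[x_0-r_0,x_0+r_0]\times[0,T)$. This gives the required neighborhood and proves Theorem B. ∎

**Proof of Theorem A.** For Lipschitz $\omega_0$, the integral in (Z) is $O(r)$, and $2/a-1\le1$ when $a\ge1$. So Theorem B applies. Functions in $H^s$ with $s>3/2$ are Lipschitz, and higher regularity persists by the local theory. ∎

## References

[BKP] M. Bauer, B. Kolev, S. C. Preston, *Geometric investigations of a vorticity model equation*, J. Differential Equations 260 (2016). arXiv:1504.08029.

[C] J. Chen, *On the regularity of the De Gregorio model for the 3D Euler equations*, J. Eur. Math. Soc. 27 (2025), 1619–1677.

[CHH] J. Chen, T. Y. Hou, D. Huang, *On the finite time blowup of the De Gregorio model for the 3D Euler equations*, Comm. Pure Appl. Math. 74 (2021), 1282–1350.

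[CLM] P. Constantin, P. D. Lax, A. Majda, *A simple one-dimensional model for the three-dimensional vorticity equation*, Comm. Pure Appl. Math. 38 (1985), 715–724.

[DG] S. De Gregorio, *On a one-dimensional model for the three-dimensional vorticity equation*, J. Stat. Phys. 59 (1990), 1251–1263.

[EJ] T. M. Elgindi, I.-J. Jeong, *On the effects of advection and vortex stretching*, Arch. Ration. Mech. Anal. 235 (2020). arXiv:1701.04050.

[HQS1] T. Y. Hou, X. Qin, P. Song, *The periodic generalized Constantin–Lax–Majda equation II: Global regularity and singularity formation*, arXiv:2611.36523.

[HQS2] T. Y. Hou, X. Qin, P. Song, *Self-similar singularity and global regularity for the hyper-convective generalized Constantin–Lax–Majda equation*, arXiv:2611.36100.

[JSS] H. Jia, S. Stewart, V. Šverák, *On the De Gregorio modification of the Constantin–Lax–Majda model*, Arch. Ration. Mech. Anal. 231 (2019), 1269–1304.

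[LLR] Z. Lei, J. Liu, X. Ren, *On the Constantin–Lax–Majda model with convection*, Comm. Math. Phys. 375 (2020). arXiv:1811.09754.

[LSS] P. M. Lushnikov, D. A. Silantyev, M. Siegel, *Collapse versus blow-up and global existence in the generalized Constantin–Lax–Majda equation*, J. Nonlinear Sci. 31 (2021), article 82.

[MS] W. de Melo, S. van Strien, *One-Dimensional Dynamics*, Springer, 1993.

[OSW] H. Okamoto, T. Sakajo, M. Wunsch, *On a generalization of the Constantin–Lax–Majda equation*, Nonlinearity 21 (2008), 2447–2461.

[SV] L. Silvestre, V. Vicol, *On a transport equation with nonlocal drift*, Trans. Amer. Math. Soc. 368 (2016).
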